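\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\rd{\mathrm{d}}
\def\re{\mathrm{e}}
\def\ri{\mathrm{i}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\K{{\mathscr K}}
\def\Z{{\mathscr Z}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Random matrix Stieltjes series]{Random matrix Stieltjes series and the
localisation length of a disordered strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_1,s_2,\ldots$ be independent $W\times W$ Wishart matrices, real
($\beta=1$) or complex ($\beta=2$). The Stieltjes continued fraction with these
coefficients is governed by the wave equation of a disordered strip of width $W$.
We compute each of the Lyapunov exponents of this strip, at every energy and every
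strength of the disorder, in terms of Bessel functions of matrix argument. This
gives exact formulae for the localisation length, the density of states and the
rate of convergence of the matrix Pad\'e approximants. We then let $W\to\infty$,
with the energy and the disorder fixed in a range that does not depend on $W$, and
prove that the localisation length is asymptotic to $\beta W/\Gamma$, where
$\Gamma$ is an explicit algebraic function independent of $\beta$. In particular,
breaking time-reversal symmetry doubles the localisation length.
\end{abstract}

\maketitle

\section{Introduction}
Let $\F$ be $\mathbb R$ or $\mathbb C$, and set $\beta=1$ or $2$ accordingly.
A sequence $s_1,s_2,\ldots$ of positive definite $W\times W$ matrices over $\F$
defines the continued fraction
\begin{equation}
S(t):=\Bigl(s_1+t\bigl(s_2+t\,(s_3+\cdots)^{-1}\bigr)^{-1}\Bigr)^{-1},
\qquad t\in{\mathbb C}\setminus(-\infty,0].
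\label{fraction}
\end{equation}
Its truncation $S_n$ at $s_n$ is a diagonal or near-diagonal matrix Pad\'e
approximant of $S$. For $W=1$ and independent gamma-distributed $s_n$, Marklof,
Tourigny \& Wo{\l}owski (2007) found the rate of convergence of $S_n$ and the
distribution of its poles in closed form. They did so by computing the Lyapunov
exponent of a disordered chain.

For $W>1$ the chain becomes a strip, with $W$ positive Lyapunov exponents. The
classical method of Dyson (1953) concerns only their sum. However, both the Pad\'e
error and the localisation of waves are controlled by the {\em smallest} of them.
Two questions arise:
\begin{enumerate}
\item Is there a lattice strip whose individual exponents can be computed?
\item What is the exact behaviour of the smallest exponent as $W\to\infty$, when
the disorder is held fixed?
\end{enumerate}
We answer the first question, and for the resulting model we answer the second in
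a range of parameters independent of $W$. After introducing the objects involved,
we state the results as two theorems.

\subsection{The disordered strip}
The denominators of the $S_n$ satisfy, up to a power of $\sqrt t$, the difference
equation
\begin{equation}
u_{n+1}-u_{n-1}=\frac{s_{n+1}}{\sqrt t}\,u_n .
\label{difference}
\end{equation}
When the $s_n$ are independent and identically distributed, we denote by
$\gamma_1(t)\ge\cdots\ge\gamma_{2W}(t)$ the Lyapunov exponents of the product of
the transfer matrices $(u_{n-1},u_n)\mapsto(u_n,u_{n+1})$.

On the cut, write $t=-1/\lambda$ and $\sqrt t=\ri/\sqrt\lambda$ with $\lambda>0$.
Multiplication of $u_n$ by $\ri^n$ turns equation (\ref{difference}) into
\begin{equation}
u_{n+1}+u_{n-1}=\sqrt\lambda\,s_{n+1}u_n .
\label{wave}
\end{equation}
This is the wave equation of a chain with $W$ orbitals per site and a random matrix
potential, of the kind introduced by Wegner (1979). It has time-reversal symmetry
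when $\beta=1$. Its {\em localisation length} is $1/\gamma_W$.

Let $u_n$ be the matrix solution of equation (\ref{difference}) with $u_{-1}=0$ and
$u_0=I$. We shall see that $\det(t^{n/2}u_n)$ is a polynomial with negative zeros
$-1/\lambda_{n,i}$; these give the poles of $S_n$. The {\em density of states}
$\varrho$ is the density of the weak limit of the normalised counting measures of
the $\lambda_{n,i}$.

\subsection{Bessel functions of matrix argument}
Let $\Omega_j$ be the cone of positive definite $j\times j$ matrices over $\F$. Put
$$
\rho_j:=1+\beta(j-1)/2,\qquad \rd^*x:=(\det x)^{-\rho_j}\,\rd x .
$$
The measure $\rd^*x$ is invariant under $x\mapsto g^*xg$ and $x\mapsto x^{-1}$. For
this and the other standard Jacobians that we use, see Faraut \& Kor\'anyi (1994).
The Bessel function of Herz (1955) is
$$
\K_a(V):=\int_{\Omega_j}(\det x)^a\,\re^{-\tr V(x+x^{-1})}\,\rd^*x,
\qquad V\in\Omega_j .
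$$
For $j=1$ it equals $2K_a(2V)$. We write
$$
\Theta(\zeta):=\K_a(\zeta I_W).
$$
This function is entire in $a$ and continues analytically to $|\arg\zeta|<\pi$
(Appendix \ref{appendix}). For $\beta=2$, Andr\'eief's identity shows that it is a
constant multiple of $\det[K_{a+i-k}(2\zeta)]_{i,k=1}^W$.

Finally, for $t=|t|\re^{\ri\chi}\ne0$ and $1\le j\le W$, we define
\begin{equation}
\Z_j(t):=\int_{\Omega_j}\K_a(V)\,(\det V)^{-\beta(W-j)/2}\,
\re^{-|t|\tr V^{-1}-2\cos\chi\,\tr V}\,\rd^*V ,
\label{Zj}
\end{equation}
and $\Z_0:=1$. We prove in Appendix \ref{appendix} that these integrals are finite
for every real $a$, and that
\begin{equation}
\Z_W(t)=\bigl|\Theta(\sqrt t)\bigr|^2 .
\label{macdonald}
\end{equation}

\subsection{The Wishart distribution: statement of the main results}
From now on the $s_n$ are independent, with the Wishart distribution
\begin{equation}
\mu(\rd s)=\text{const}\,(\det s)^a\,\re^{-\tr s}\,\rd^*s,
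\qquad a>\beta(W-1)/2 .
\label{wishart}
\end{equation}
Thus $\E s_n=aI$; a scale parameter would merely rescale $t$. We call $t$
{\em admissible} if $t\in\F\setminus\{0\}$. The whole cut $t<0$ is admissible for
both values of $\beta$.

\begin{theorem}\label{exactTheorem}
For every $W\ge1$ and every $a>\beta(W-1)/2$, the following holds.
\begin{enumerate}
\item For admissible $t$ we have $\gamma_W(t)>0$ and
$$
\gamma_j(t)=\frac12\,\partial_a\ln\frac{\Z_j(t)}{\Z_{j-1}(t)},\qquad 1\le j\le W .
$$
\item For $\lambda>0$, the number
$$
c(\lambda):=-\Imag\frac{\zeta\,\Theta'(\zeta)}{\Theta(\zeta)},
\qquad \zeta=\frac{\ri}{\sqrt\lambda},
$$
is positive, and the inverse localisation length is
$$
\gamma_W(-1/\lambda)=-\tfrac12\,\partial_a\ln c(\lambda).
$$
\item Almost surely, the density of states exists and equals
$$
\varrho(\lambda)=-\frac{\partial_a c(\lambda)}{\pi W\lambda}.
$$
\item For each admissible $t$ off the cut, almost surely,
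$$
\lim_{n\to\infty}\frac{\ln\|S(t)-S_n(t)\|}{n}
=-\,\partial_a\ln\frac{\Z_W(t)}{\Z_{W-1}(t)} .
$$
\end{enumerate}
\end{theorem}

For $W=1$ these are the formulae of Marklof {\em et al.} (2007). For general $W$,
the largest exponent involves only a one-dimensional integral:
$$
\gamma_1(t)=\frac12\,\partial_a\ln\int_0^\infty K_a(2v)\,v^{-\rho_W}
\re^{-|t|/v-2v\cos\chi}\,\rd v .
$$

For wide strips the natural scaling is
\begin{equation}
M:=\frac{\beta W}{2},\qquad a=M\alpha,\qquad \sqrt\lambda=\frac xM,
\qquad E:=\alpha x .
\label{scaling}
\end{equation}
The potential in equation (\ref{wave}) is then $E\,s_{n+1}/a$. The matrix
$s_{n+1}/a$ has mean $I$, and its limiting spectral distribution has variance
$1/\alpha$ for both values of $\beta$. So $E$ is the energy, $1/\alpha$ is the
strength of the disorder, and the band of the strip without disorder is $|E|<2$.

\begin{theorem}\label{wideTheorem}
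For every $\delta>0$ there is $x_0>0$ with the following property. Fix $\alpha>1$
and $0<x<x_0$ with $E\le2-\delta$. Then
$$
\beta W\,\gamma_W=\Gamma+O(1/W)\quad\text{as $W\to\infty$},\qquad
\Gamma:=\frac{\alpha\,|\xi|^2}{|1+\xi|^2\,\bigl(1-4|\xi|^2\Real\xi/x^2\bigr)}>0,
$$
where $\xi$ is the unique solution in the lower half-plane of
\begin{equation}
\frac{\alpha^2}{(1+\xi)^2}-\frac1{\xi^2}=\frac4{x^2}.
\label{quartic}
\end{equation}
In particular, the ratio of the localisation lengths of the complex and the real
strip tends to $2$.
\end{theorem}

Since $x=E/\alpha$, the theorem covers every energy $0<E<2$ at sufficiently weak
fixed disorder, and every disorder at sufficiently low fixed energy. As $x\to0$ one
has $\Gamma\sim E^2/[\alpha(4-E^2)]$. We do not prove the wide-strip limit outside
this range, and we make no claim about distributions other than (\ref{wishart}).

\subsection{Relation to other work}
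The scalar gamma model goes back to Letac \& Seshadri (1983) for $t>0$, and to
Marklof {\em et al.} (2007, 2008) for complex $t$. Bernadac (1995) found the law of
the matrix fraction (\ref{fraction}) for $t>0$, which determines the sum
$\gamma_1+\cdots+\gamma_W$ there. Complete Lyapunov spectra are known for products
of isotropic matrices (Newman 1986; Forrester 2013), but those products have no
spectral parameter.

The closest result is that of Grabsch (2026), who treats the multichannel
Schr\"odinger equation with a white-noise potential. He obtains the Lyapunov
spectrum of that continuum model from an explicit stationary distribution, relates
the smallest exponent to the density of states, and draws consequences for its
scaling behaviour. The first three parts of theorem \ref{exactTheorem} are lattice
counterparts of his findings, and the observation that formulae of this type exist
is his. White noise describes a lattice only in a limit of weak disorder. The
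Wishart strip is solved here at arbitrary disorder, throughout the spectrum and,
for $\beta=2$, at complex $t$.

That the localisation length should be proportional to $\beta W$ was predicted by
Dorokhov (1983) and by Efetov \& Larkin (1983); see Fyodorov \& Mirlin (1991) for
band matrices and Beenakker (1997) for a review. Perturbative results, in which the
disorder tends to zero at fixed $W$, are due to Schulz-Baldes (2004) and R\"omer \&
Schulz-Baldes (2010). At fixed disorder, a line of work starting with Schenker
(2009) led to the proof by Drogin (2025) of localisation on the predicted scale.
Fan \& Zou (2026) review this work, including Drogin's bounds on the exponents of
the Gaussian block model. We know of no earlier proof, for a lattice model at fixed
disorder, of an exact value for $\lim W\gamma_W$ or of the factor $2$.

The proof of theorem \ref{wideTheorem} uses a complex version of the change of
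variables of Shcherbina (2014) and Bekerman, Figalli \& Guionnet (2015). Related
arguments for complex polynomial potentials are given by Guionnet, Kozlowski \&
Little (2024).

The paper is organised as follows. In \S\ref{exponentSection} we attach to $j$
solutions of the difference equation a pair of positive matrices that record their
past, and we find the stationary law of the resulting Markov chain. This proves the
first part of theorem \ref{exactTheorem}. The second part is proved in
\S\ref{lengthSection}, and the other two in \S\ref{rateSection}. Theorem
\ref{wideTheorem} is proved in \S\ref{wideSection}.

\section{The formula for the Lyapunov exponents}\label{exponentSection}
Let $t$ be admissible. Put $(\varepsilon,z)=(1,1/\sqrt t)$ off the cut, and
$(\varepsilon,z)=(-1,\sqrt\lambda)$ for $t=-1/\lambda$. Then $z\in\F$ and
$t=\varepsilon/z^2$, and equations (\ref{difference}) and (\ref{wave}) both read
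$$
u_{n+1}=z\,s_{n+1}u_n+\varepsilon u_{n-1}.
$$
Fix $1\le j\le W$ and let the $u_n$ be $W\times j$ matrices over $\F$. Suppose that
$U_n\in\Omega_j$ satisfy
\begin{equation}
U_{n+1}=U_{n-1}+u_n^*s_{n+1}u_n .
\label{memory}
\end{equation}
If the relation $u_{n-1}^*u_n=zU_n+\varepsilon\bar zU_{n-1}$ holds for one $n$, then
it holds for the next, because
$$
u_n^*u_{n+1}=z(U_{n+1}-U_{n-1})+\varepsilon(\bar zU_n+\varepsilon zU_{n-1}).
$$
We therefore have a Markov chain
\begin{equation}
(p,q,U,V)\longmapsto(q,\;zsq+\varepsilon p,\;V,\;U+q^*sq),\qquad s\sim\mu,
\label{chain}
\end{equation}
on the set of quadruples with $p,q\in\F^{W\times j}$, $U,V\in\Omega_j$ and
$p^*q=zV+\varepsilon\bar zU$. On the part of this set where $p$ and $q$ have rank
$j$, define the measure
\begin{multline}
{\mathfrak m}:=(\det U)^{-a-\rho_W}(\det V)^{a-\rho_W}\,
\re^{-|t|\tr(pU^{-1}p^*+qV^{-1}q^*)}\\
\times\delta(p^*q-zV-\varepsilon\bar zU)\;\rd p\,\rd q\,\rd U\,\rd V ,
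\label{measure}
\end{multline}
where $\delta$ is the Dirac distribution on $\F^{j\times j}$. The constraint is
linear in $p$ for fixed $q$, and linear in $q$ for fixed $p$; so either variable may
be used to integrate out $\delta$.

The group $\mathrm{GL}_j(\F)$ acts by
$(p,q,U,V)\mapsto(pg,qg,g^*Ug,g^*Vg)$, and this action commutes with the chain. It
multiplies $\mathfrak m$ by $|\det g|$ raised to the power
$$
-4\rho_W-2\beta j+2\beta W+4\rho_j=0 .
$$
So $\mathfrak m$ is invariant under the action. The measure and the transition
kernel are also unchanged when $p$ and $q$ are multiplied on the left by the same
unitary matrix.

We need a known convolution identity (Bernadac 1995), whose proof is short. For
$B\in\Omega_j$, let
$$
{\mathfrak g}_{a,B}(\rd U):=(\det U)^a\,\re^{-\tr(U+BU^{-1})}\,\rd^*U .
$$

\begin{lemma}\label{convolutionLemma}
The convolution of ${\mathfrak g}_{-a,B}$ with the $j\times j$ Wishart distribution
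of parameter $a$ is $(\det B)^{-a}\,{\mathfrak g}_{a,B}$.
\end{lemma}

\begin{proof}
Given $A\in\Omega_j$, let $H\in\Omega_j$ solve $HAH=B$. The substitution
$U\mapsto HU^{-1}H$ gives
$$
\int(\det U)^{-a}\re^{-\tr(AU+BU^{-1})}\rd^*U
=\Bigl(\frac{\det A}{\det B}\Bigr)^a\int(\det U)^{a}\re^{-\tr(AU+BU^{-1})}\rd^*U .
$$
The Laplace transform of the Wishart distribution at $A-I$ is $(\det A)^{-a}$.
Hence the two measures have the same Laplace transform.
\end{proof}

\begin{proposition}\label{invarianceProposition}
The measure $\mathfrak m$ is invariant for the chain (\ref{chain}).
\end{proposition}

\begin{proof}
The pair $(q,V)$ is not altered by a step; it becomes the first and third
coordinates. So we disintegrate $\mathfrak m$ over $(q,V)$ before the step, and over
the first and third coordinates after it, and we compare the fibres. By the two
symmetries just noted, we may take $q=\binom{I_j}{0}$. Split all matrices into
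blocks accordingly.

Before the step, the constraint gives $p_1=\bar zV+\varepsilon zU$. Since
$|t|=|z|^{-2}$,
$$
|t|\tr pU^{-1}p^*=\tr(U+V^2U^{-1})+2\cos\chi\,\tr V+|t|\tr p_2U^{-1}p_2^* .
$$
Let ${\mathscr N}_U$ be the Gaussian probability measure on $\F^{(W-j)\times j}$ with
density proportional to $\re^{-\tr yU^{-1}y^*}$. Its normalising constant is
proportional to $(\det U)^{\rho_W-\rho_j}$. In the coordinates $U$ and
$y=\varepsilon p_2/z$, the measure on the fibre is therefore
\begin{equation}
w(V)\,(\det V)^{a}\;{\mathfrak g}_{-a,V^2}(\rd U)\;{\mathscr N}_U(\rd y),
\label{before}
\end{equation}
where $w(V)=C(\det V)^{-\rho_W}\re^{-|t|\tr V^{-1}-2\cos\chi\,\tr V}$ and $C$ does not
depend on $a$.

Now consider the points $(q,q',V,V')$, with the same $q$ and $V$. The constraint
gives $q_1'=zV'+\varepsilon\bar zV$. The same calculation shows that, in the
coordinates $V'$ and $y'=q_2'/z$, the measure on this fibre is
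\begin{equation}
w(V)\,(\det V)^{-a}\;{\mathfrak g}_{a,V^2}(\rd V')\;{\mathscr N}_{V'}(\rd y').
\label{after}
\end{equation}

In these coordinates the step is
$$
V'=U+s_{11},\qquad y'=y+s_{21}.
$$
By integrating out the Schur complement of $s_{11}$ in equation (\ref{wishart}), we
see that $s_{11}$ is a $j\times j$ Wishart matrix of parameter $a$ and that, given
$s_{11}$, the block $s_{21}$ has the law ${\mathscr N}_{s_{11}}$. Hence, given $U$ and
$s_{11}$, the law of $y'$ is
${\mathscr N}_U*{\mathscr N}_{s_{11}}={\mathscr N}_{V'}$. By lemma
\ref{convolutionLemma}, the step takes (\ref{before}) to (\ref{after}).
\end{proof}

The group $\mathrm{GL}_j(\F)$ is unimodular and acts freely and properly. So
$\mathfrak m$ is the product of Haar measure along the orbits and a measure
$\bar{\mathfrak m}$ on the quotient. Averaging over orbits commutes with the
transition kernel, and therefore $\bar{\mathfrak m}$ is invariant for the quotient
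chain. In the representatives with $q^*q=I_j$, it is obtained by taking $q$
uniformly distributed, $V$ Lebesgue-distributed, and the measure (\ref{before}) on
the fibre.

The substitution $U=V^{1/2}x^{-1}V^{1/2}$ shows that
$(\det V)^a{\mathfrak g}_{-a,V^2}$ has total mass $\K_a(V)$. So the mass of
$\bar{\mathfrak m}$ is $\Z_j(t)$, times a constant independent of $a$. Let $\pi_j$ be
the normalised measure. The parameter $a$ enters equation (\ref{measure}) only
through $(\det V/\det U)^a$, and the mass is finite for all real $a$. Hence
$\ln(\det V/\det U)$ is integrable, and
\begin{equation}
\int\ln\frac{\det V}{\det U}\,\rd\pi_j=\partial_a\ln\Z_j(t).
\label{mean}
\end{equation}

\begin{proof}[Proof of theorem \ref{exactTheorem}, part (1)]
Start the chain from a quadruple $(u_{-1},u_0,U_{-1},U_0)$ whose class has the law
$\pi_j$ and is independent of the $s_n$. Let
$$
G_n:=u_{n-1}^*u_{n-1}+u_n^*u_n .
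$$
Every $\mathrm{GL}_j$-invariant function of the state yields a stationary sequence.
This applies in particular to the eigenvalues of $U_n^{-1}G_n$.

First take $j=W$. By equation (\ref{memory}), $U_{n+1}\ge(1+\epsilon_n)U_{n-1}$,
where $\epsilon_n$ is a positive stationary sequence. By the ergodic theorem, the
smallest eigenvalue of $U_n$ grows exponentially. By recurrence, the same is true of
$G_n$ along a subsequence. So every non-zero vector of the initial $W$-plane has a
positive exponent. This plane meets the Oseledets subspace of exponents at most
$\gamma_W$, whose dimension exceeds $W$. Hence $\gamma_W>0$.

Next, let $j$ be arbitrary. We claim that, almost surely,
\begin{equation}
\frac1{2n}\ln\det G_n\longrightarrow\gamma_1+\cdots+\gamma_j .
\label{volume}
\end{equation}
Condition on the $s_n$. By the multiplicative ergodic theorem, the $j$-vectors that
grow at a smaller rate form a linear subspace $\mathcal S$ of the exterior power.

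If $t$ is not real, then $(U,V)\mapsto\bar zV+\varepsilon zU$ is a real-linear
isomorphism from pairs of Hermitian matrices to complex matrices. So the initial
$j$-plane has an absolutely continuous law on the Grassmannian, and it avoids
$\mathcal S$ almost surely.

If $t$ is real, then so is $z$, and the initial plane is isotropic for the form
$p^*q'-q^*p'$. Its law is absolutely continuous on the manifold of isotropic
$j$-planes, which is connected and real-analytic. It is therefore enough to find one
isotropic plane outside $\mathcal S$. Let $J$ be the unitary matrix of the form, and
let $T_n$ be the product of the first $n$ transfer matrices. These preserve the form
up to sign, so that $L:=\lim(T_n^*T_n)^{1/2n}$ satisfies $JLJ^{-1}=L^{-1}$. Since
$\gamma_W>0$, the top $j$ eigenvectors of $L$ span an isotropic plane. Its volume
grows at the maximal rate, and this proves (\ref{volume}).

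Finally, $n^{-1}\ln(\det G_n/\det U_n)\to0$ in probability, by stationarity. Also,
$n^{-1}\ln(\det U_n/\det U_0)$ converges in $L^1$, by the ergodic theorem, and its
mean is given by equation (\ref{mean}). Therefore
$2(\gamma_1+\cdots+\gamma_j)=\partial_a\ln\Z_j$.
\end{proof}

\section{The localisation length}\label{lengthSection}
Part (2) of theorem \ref{exactTheorem} follows from part (1) and the next
proposition.

\begin{proposition}
For $t=-1/\lambda$ we have $\Z_{W-1}(t)=C\,c(\lambda)\,\Z_W(t)$, where $C>0$ depends
only on $W$ and $\beta$.
\end{proposition}

\begin{proof}
In this proof, $C$ denotes positive constants that depend only on $W$ and $\beta$.
Let ${\mathfrak n}_j$ be the measure on $\Omega_j$ whose total mass is the integral
(\ref{Zj}), with $\chi=\pi$. For small $\epsilon>0$, put $\epsilon'=2-2\cos\epsilon$.
By equation (\ref{macdonald}),
\begin{equation}
\int\bigl(1-\re^{-\epsilon'\tr V}\bigr)\,{\mathfrak n}_W(\rd V)
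=|\Theta(\zeta)|^2-|\Theta(\zeta\re^{-\ri\epsilon/2})|^2
=\epsilon\,c(\lambda)\,\Z_W+O(\epsilon^2).
\label{tail}
\end{equation}
We shall see that the left-hand side is dominated by matrices with one large
eigenvalue.

Let $V=V'\oplus v$, with $V'\in\Omega_{W-1}$ and $v>0$. In the integral that defines
$\K_a(V)$, write
$$
x=\begin{pmatrix}x'&x'w\\ w^*x'&w^*x'w+y\end{pmatrix},
\qquad x'\in\Omega_{W-1},\quad w\in\F^{W-1},\quad y>0 .
$$
Then $\det x=y\det x'$ and $\rd x=(\det x')^\beta\,\rd x'\,\rd w\,\rd y$, and
$$
\tr V(x+x^{-1})=\tr V'(x'+x'^{-1})+v(y+y^{-1})+w^*(vx'+V'/y)w .
$$
The integral over $w$ is Gaussian, and we obtain
$$
\K_a(V)=C\iint\frac{(y\det x')^a\,\re^{-\tr V'(x'+x'^{-1})-v(y+1/y)}}
{\det(vyI+x'^{-1}V')^{\beta/2}}\,\rd^*x'\,\frac{\rd y}y .
$$
The determinant in the denominator is at least $(vy)^{W-1}$, and $y$ concentrates at
$1$ as $v\to\infty$. So the ratio
$$
v^{\rho_W-1/2}\,\re^{2v}\,\K_a(V'\oplus v)\big/\K_a(V')
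$$
is bounded, uniformly in $V'$ and $v\ge1$. For fixed $V'$ it tends to a constant $C$
as $v\to\infty$.

Now let $v$ be the largest eigenvalue of $V$, and let $V'$ carry the others. By
Weyl's integration formula, ${\mathfrak n}_W$ acts on invariant functions as
$k(V',v)\,\rd v\,{\mathfrak n}_{W-1}(\rd V')$, where, for $V'<vI$,
$$
k(V',v)=C\,v^{-\rho_W}\,\re^{2v-|t|/v}\,\det(vI-V')^\beta\,
\frac{\K_a(V'\oplus v)}{\K_a(V')},
$$
and $k=0$ otherwise. Since $\beta(W-1)=2\rho_W-2$, the function $v^{3/2}k(V',v)$ is
bounded for $v\ge1$ and tends to a constant $C$.

The region $v\le1$ contributes $O(\epsilon')$ to the left-hand side of equation
(\ref{tail}). In the region $v>1$, substitute $v=u/\epsilon'$ and use the bound
$1-\re^{-\epsilon'\tr V}\le\min(1,Wu)$. By dominated convergence, the left-hand side
is asymptotic to
$$
C\sqrt{\epsilon'}\;\Z_{W-1}\int_0^\infty(1-\re^{-u})\,u^{-3/2}\,\rd u .
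$$
Since $\sqrt{\epsilon'}\sim\epsilon$, the proposition follows.
\end{proof}

\section{The rate of convergence and the density of states}\label{rateSection}
Let $t$ lie off the cut, and put $d_n=s_n/\sqrt t$. Let $u_n$ be the $W\times W$
solution of equation (\ref{difference}) with $u_{-1}=0$ and $u_0=I$. Then
$$
X_n:=u_{n-1}u_n^{-1}=(d_n+X_{n-1})^{-1},\qquad X_0=0 .
$$
The Hermitian part of $d_n$ is a positive multiple of $s_n$. By induction, $u_n$ is
invertible, $X_n$ has a positive Hermitian part, and $\|X_n\|\le C\|s_n^{-1}\|$. Note
also that $\ln\|s_n^{\pm1}\|=o(n)$ almost surely.

\begin{lemma}\label{singularLemma}
For admissible $t$ off the cut, the singular values of $u_n$ almost surely have the
exponential growth rates $\gamma_1(t),\ldots,\gamma_W(t)$.
\end{lemma}

\begin{proof}
The form $p^*q'-q^*p'$, evaluated on a solution at $\bar t$ and a solution at $t$, is
conserved up to sign. Hence $\gamma_{W+1}(t)=-\gamma_W(\bar t)<0$. For a non-zero
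vector solution with $u_{-1}=0$, the sequence $\Real(u_n^*u_{n+1})$ is positive and
increasing, so the solution does not decay. The plane $u_{-1}=0$ is therefore
complementary to the stable Oseledets subspace, and the singular values of
$\binom{u_{n-1}}{u_n}=\binom{X_n}{I}u_n$ have the stated rates. Since
$\|X_n\|\le\re^{o(n)}$, so do those of $u_n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{exactTheorem}, part (4)]
The matrix $\sqrt t\,S_n$ is the top left block of the inverse of the block
tridiagonal matrix with diagonal $d_1,\ldots,d_n$, superdiagonal $I$ and subdiagonal
$-I$. For $m>n$, the Schur complement formula gives
\begin{equation}
\sqrt t\,(S_m-S_n)=(-1)^n\,X_1\cdots X_n\,(d_{n+1}+X_n+Y)^{-1}\,X_n\cdots X_1 ,
\label{error}
\end{equation}
where $Y$ is $\sqrt t$ times the fraction built from $s_{n+2},\ldots,s_m$. We have
$$
X_1\cdots X_n=u_n(t)^{-1},\qquad X_n\cdots X_1=\bigl(u_n(\bar t)^{-1}\bigr)^* .
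$$
By lemma \ref{singularLemma} and part (1), both products have norm
$\re^{-n\gamma_W+o(n)}$. The middle factor has norm at most $C\|s_{n+1}^{-1}\|$. So
the fraction converges, equation (\ref{error}) holds with $S$ in place of $S_m$, and
$\|S-S_n\|\le\re^{-2n\gamma_W+o(n)}$.

For the reverse inequality, let $e,e'\in\F^W$ be the unit singular vectors, on the
side of the middle factor, that realise the norms of the two products. It is enough
to show that
$$
|e^*(d_{n+1}+X_n+Y)^{-1}e'|\ge\re^{-o(n)} .
$$
The determinant of $d_{n+1}+X_n+Y$ is at most $\re^{o(n)}$ in modulus. Condition on
all the coefficients except $s=s_{n+1}$; this fixes $e$, $e'$, $X_n$ and $Y$. Then
$e^*\mathrm{adj}(d_{n+1}+X_n+Y)e'$ is a polynomial in $s$ whose part of highest
degree is $t^{-(W-1)/2}e^*\mathrm{adj}(s)e'$. By compactness, the norm of this part
is bounded below uniformly in $e$ and $e'$.

The Wishart density has exponential tails and belongs to $L^p$ for some $p>1$. By
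the Remez inequality, the probability that the polynomial is smaller than
$\re^{-\epsilon n}$ is therefore summable, for each $\epsilon>0$. The Borel--Cantelli
lemma shows that the rate is $-2\gamma_W$, and part (1) gives its value.
\end{proof}

\begin{proof}[Proof of theorem \ref{exactTheorem}, part (3)]
The matrix $t^{n/2}u_n$ is a polynomial in $t$ of degree $\lfloor n/2\rfloor$, with a
positive definite leading coefficient. It is invertible off the cut, and it equals
$s_n\cdots s_1$ at $t=0$. Hence
$$
\det u_n=t^{-nW/2}\prod_{k=1}^n\det s_k
\prod_{i=1}^{W\lfloor n/2\rfloor}(1+\lambda_{n,i}t),\qquad\lambda_{n,i}>0 .
$$
Let $\kappa_n$ be the normalised counting measure of the $\lambda_{n,i}$, and put
$\Lambda(t):=\partial_a\ln\Theta(\sqrt t)$. By equation (\ref{macdonald}), $\Theta$
does not vanish for $|\arg\zeta|\le\pi/2$. So $\Lambda$ is analytic off the cut and
continues analytically across it from either side.

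By lemma \ref{singularLemma}, part (1) and monotonicity in $t$, we have almost
surely, for all $t>0$,
$$
\frac W2\int\ln(1+\lambda t)\,\kappa_n(\rd\lambda)\longrightarrow
\Lambda(t)+\frac W2\ln t-\E\ln\det s_1 .
$$
In particular the $\kappa_n$ are tight. The functions on the left are concave in $t$,
so their derivatives converge too. Hence $\kappa_n$ converges weakly to the measure
$\kappa$ determined by
$$
\frac W2\int\frac{\kappa(\rd\lambda)}{1+\lambda t}=-t\Lambda'(t).
$$
There is no atom at $0$, for otherwise $\Lambda(t)$, which is positive for $t>0$,
would tend to $-\infty$ as $t\to\infty$. Stieltjes inversion at $t=-1/\lambda+\ri0$
now gives
$$
\tfrac12\pi W\lambda\,\varrho(\lambda)=\Imag\,[t\Lambda'(t)]
=-\tfrac12\,\partial_ac(\lambda). \qedhere
$$
\end{proof}

\section{Wide strips}\label{wideSection}
To use part (2) of theorem \ref{exactTheorem}, we need the asymptotic behaviour of a
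derivative with respect to $a$. We obtain it by estimating $\Theta'/\Theta$ for
complex $a$. In the notation (\ref{scaling}), let
$$
\zeta=\ri M/x,\qquad a=M(\alpha+b),\qquad b\in{\mathbb C},\quad|b|\le1 .
$$

\begin{proposition}\label{wideProposition}
Under the assumptions of theorem \ref{wideTheorem}, and uniformly in $b$, we have
$\Theta(\zeta)\ne0$ for large $W$ and
$$
\frac{\zeta\,\Theta'(\zeta)}{\Theta(\zeta)}=-MW\,\bigl[\Phi(b)+O(1/W)\bigr],
\qquad
\Phi(b):=\frac1\xi+\frac12+\frac{(\alpha+b)^2\xi^2}{2(1+\xi)^2}.
$$
Here $\xi$ is analytic in $b$, solves equation (\ref{quartic}) with $\alpha+b$ in
place of $\alpha$, and satisfies $\xi=-\ri x\,(4-E^2)^{-1/2}\,(1+O(\sqrt x))$.
\end{proposition}

\begin{proof}
Put $\eta=\sqrt x$. Constants $C$ depend only on $\delta$, and constants $C_R$ may
also depend on a large number $R$ chosen in step 3. We fix $R$ first, and then take
$\eta$ small.

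\smallskip
{\em Step 1: the contour.} We use the representation (\ref{eigenvalues}) of
$\Theta$, in which
$$
a\theta-2\zeta\cosh\theta=\frac Mx\,f(\theta)+Mb\,\theta,\qquad
f(\theta):=E\theta-2\ri\cosh\theta .
$$
The function $f$ has the critical point $\theta_*=-\ri\arcsin(E/2)$, with
$f''(\theta_*)=-\ri\sqrt{4-E^2}$. Write $\theta=u+\ri v$. In the strip $|v|<\pi/2$,
the curve $\Imag f=\Imag f(\theta_*)$ has the equation $\cosh u=\ell(v)/\cos v$, where
$\ell$ is the tangent line to the cosine at $\Imag\theta_*$. Its descending branch is
Debye's contour. It runs from $-\infty+\ri\pi/2$ to $\infty-\ri\pi/2$ and meets no
other critical point. Parametrise it by $\varphi:{\mathbb R}\to{\mathbb C}$, with
$$
f(\varphi(y))=f(\theta_*)-y^2/2 .
$$
Then $\varphi$ is analytic in a disc about $0$, with
$\varphi'(0)^2=-\ri/\sqrt{4-E^2}$, and $\varphi'=-y/f'(\varphi)$ is bounded on
$\mathbb R$. The radius of the disc and the bound are uniform for $0\le E\le2-\delta$.

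We integrate along $\theta(r):=\varphi(\eta\psi(r))$, $r\in{\mathbb R}$, where $\psi$
is a small complex perturbation of the identity, to be chosen. Define
$$
D(r,r'):=\frac{2\sinh\frac12(\theta(r)-\theta(r'))}{\eta\,\varphi'(0)\,(r-r')},
\qquad
A(r):=\frac{r^2-\psi(r)^2}2+b\,(\theta(r)-\theta_*).
$$
Let $r_1,\ldots,r_W$ be the eigenvalues of a Gaussian self-adjoint matrix $Q$ over
$\F$, with density proportional to $\re^{-M\tr Q^2/2}$. Their limiting distribution is
the semicircle law $\sigma$ on $[-2,2]$. Up to a non-zero factor, $\Theta(\zeta)$ is
the expectation of
\begin{equation}
\prod_{i<k}D(r_i,r_k)^\beta\,\prod_iD(r_i,r_i)\,\re^{MA(r_i)} .
\label{product}
\end{equation}
To obtain $\Theta'(\zeta)$, one inserts the factor $-2\sum_i\cosh\theta(r_i)$.

\smallskip
{\em Step 2: the choice of $\psi$.} We look for $\psi(r)=r+h(r)$ such that
\begin{equation}
A(r)+2\int\ln D(r,r')\,\sigma(\rd r')\quad\text{is independent of $r$.}
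\label{transport}
\end{equation}
Let $h$ belong to the Banach algebra $\mathcal A$ of power series with the norm
$\sum|h_k|(3R)^k$. For $|r'|\le2$, the map
$$
h\longmapsto\Delta h:=\frac{h(r)-h(r')}{r-r'}
$$
has norm at most $1/(3R-2)$ on $\mathcal A$. Moreover
$$
\ln D=\ln(1+\Delta h)+B\bigl(\eta\psi(r),\eta\psi(r')\bigr),
$$
where $B$ is analytic near $(0,0)$ and vanishes there. So the expression in
(\ref{transport}) is an analytic function of $(h,\eta,b)$ with values in $\mathcal A$
modulo constants. It vanishes for $h=0$ and $\eta=0$, and its derivative in $h$ there
is
$$
h\longmapsto-rh+2\int\Delta h\,\sigma(\rd r').
$$
The first term is $3R$ times an isometry of $\mathcal A$ onto $\mathcal A$ modulo
constants, and the second has norm at most $2/(3R-2)$. The implicit function theorem
therefore gives a solution $h$, analytic in $b$, with $\|h\|\le C_R\eta$. For this
solution, $\ln D$ is analytic and bounded by $C_R\eta$ on $|r|,|r'|\le2R$.

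On the real line we now multiply $h$ by a smooth cut-off, equal to $1$ on $[-R,R]$
and to $0$ outside $[-2R,2R]$. This defines the contour. Equation (\ref{transport})
still holds on $[-R,R]$ and, for small $\eta$ and all real $r,r'$,
\begin{equation}
|D(r,r')|\le C\re^{C\eta(|r|+|r'|)},\qquad|A(r)|\le1+C\eta|r| .
\label{global}
\end{equation}

\smallskip
{\em Step 3: the expectation.} Let $\bar r_i$ be the point of $[-R,R]$ nearest to
$r_i$, and put
\begin{gather*}
{\mathcal L}:=\sum_i\delta_{\bar r_i}-W\sigma,\\
H:=\frac\beta2\iint\ln D\,\rd{\mathcal L}\,\rd{\mathcal L}
+\Bigl(1-\frac\beta2\Bigr)\int\ln D(r,r)\,{\mathcal L}(\rd r).
\end{gather*}
Since $\beta W=2M$, equation (\ref{transport}) shows that the product
(\ref{product}), evaluated at the $\bar r_i$, is $\re^H$ times a non-random non-zero
constant. Let $\Xi$ be the product (\ref{product}) divided by this constant. Then
$\Xi=\re^H$ when all the $r_i$ lie in $[-R,R]$.

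Let $d$ be the Euclidean distance from $(r_1,\ldots,r_W)$ to the cube $[-3,3]^W$. The
factors of $\Xi/\re^H$ that differ from $1$ all involve an eigenvalue outside
$[-R,R]$. So, by (\ref{global}),
\begin{equation}
|\Xi|\le|\re^H|\exp\Bigl(CM\sum_{|r_i|>R}(1+|r_i|)\Bigr)\le|\re^H|\,\re^{Md^2/16},
\label{outliers}
\end{equation}
provided that $R$ is chosen large enough in terms of $C$.

The ordered eigenvalues are a $1$-Lipschitz function of $Q$, and $d=0$ with
probability tending to one. By Gaussian concentration,
${\mathbb P}(d>u)\le\re^{-Mu^2/2}$ for large $W$. Hence
\begin{equation}
\E\bigl[\re^{Md^2/4};\,d>R-3\bigr]\longrightarrow0\quad\text{as $W\to\infty$}.
\label{rare}
\end{equation}

Consider next $Y_k:=\int(r/R)^k\,{\mathcal L}(\rd r)$, $k\ge1$. This is a Lipschitz
function of $Q$ with constant at most $k\sqrt W$. The mean spectral distribution of
$Q$ is within Kolmogorov distance $C/W$ of $\sigma$; see G\"otze \& Tikhomirov (2005)
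for $\beta=2$ and Timushev, Tikhomirov \& Kholopov (2008) for $\beta=1$. So
$|\E Y_k|\le C$, and Gaussian concentration gives
$$
\E\exp\bigl(Y_k^2/(Ck^2)\bigr)\le2 .
$$
Cauchy's estimates for the Taylor coefficients of $\ln D$ give
$$
|H|\le C_R\,\eta\,\Bigl(1+\sum_k2^{-k}Y_k^2\Bigr).
$$
By Jensen's inequality, $\E|\re^H-1|^4$ is as small as we please when $\eta$ is small,
uniformly in $W$ and $b$.

Combining this with (\ref{outliers}) and (\ref{rare}), we find that $|\E\,\Xi|\ge1/2$
for large $W$, and that $\E|\Xi|^2$ is bounded. Finally,
$$
\sum_i\cosh\theta(r_i)-W\int\cosh\theta\,\rd\sigma
$$
is the sum of two terms. The first is $\int\cosh\theta\,\rd{\mathcal L}$, which is
bounded in $L^2$ by the estimates on the $Y_k$. The second vanishes unless $d>R-3$,
and is at most $\re^{Md^2/16}$ for large $W$. Therefore
\begin{equation}
\frac{\Theta'(\zeta)}{\Theta(\zeta)}=-W\int2\cosh\theta\,\rd\sigma+O(1).
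\label{logDerivative}
\end{equation}

\smallskip
{\em Step 4: the leading term.} Put $\omega=\ri/x$ and $\alpha'=\alpha+b$. Let $\nu$
be the image of $\sigma$ under $r\mapsto\re^{\theta(r)}$. It is carried by a short
analytic arc near $\re^{\theta_*}$. Let
$$
G(w):=\int\frac{\nu(\rd w')}{w-w'},\qquad
P(w):=\omega-\frac{\alpha'-1}w-\frac\omega{w^2}.
$$
On $[-2,2]$, the function $2\int\ln|r-r'|\,\sigma(\rd r')-r^2/2$ is constant. Add it
to the expression in (\ref{transport}) and differentiate. The result says that the
boundary values of $G$ on the arc satisfy $G_++G_-=P$.

Write the endpoints of the arc as the zeros of
$$
\mathcal R(w)^2=w^2-2g(1+2\xi)w+g^2,
$$
where
$$
g:=\re^{(\theta(2)+\theta(-2))/2},\qquad\xi:=\sinh^2\frac{\theta(2)-\theta(-2)}4 .
$$
Thus $\xi=\eta^2\varphi'(0)^2(1+O(\eta))$, as claimed. Choose the branch of
$\mathcal R$ that is analytic off the arc and asymptotic to $w$ at infinity; then
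$\mathcal R(0)=-g$.

The quotient $(P-2G)/\mathcal R$ has no jump across the arc. Its singularities at the
endpoints are removable, because $G$ is bounded. Its only pole is at $0$, and
comparison of the leading terms at $0$ and $\infty$ gives
$$
2G(w)=P(w)-\omega\,\frac{w+1/g}{w^2}\,\mathcal R(w).
$$
Now $G$ has no simple pole at $0$, and $G\sim1/w$ at infinity. These conditions read
$$
\omega\Bigl(g-\frac{1+2\xi}g\Bigr)=\alpha'-1,\qquad
\omega\Bigl(g(1+2\xi)-\frac1g\Bigr)=\alpha'+1,
$$
or, equivalently,
\begin{equation}
\omega(g+g^{-1})=\frac1\xi,\qquad\omega(g-g^{-1})=\frac{\alpha'}{1+\xi}.
\label{endpoints}
\end{equation}
The difference of the squares of these two equations is equation (\ref{quartic}),
with $\alpha'$ in place of $\alpha$. The next terms in the expansions of $G$ at
$\infty$ and at $0$ give
$$
\int w^{\pm1}\,\nu(\rd w)=\omega\xi\,\bigl(1+(1+\xi)g^{\pm2}\bigr).
$$
By eliminating $g$ and $\omega$ with the help of equation (\ref{endpoints}), we obtain
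$\omega\int(w+w^{-1})\,\rd\nu=\Phi(b)$. Since $\zeta=M\omega$, the proposition follows
from equation (\ref{logDerivative}).
\end{proof}

\begin{proof}[Proof of theorem \ref{wideTheorem}]
The estimate in proposition \ref{wideProposition} holds on a complex disc, so Cauchy's
formula allows us to differentiate it at $b=0$. Since $\partial_a=M^{-1}\partial_b$,
we get
$$
c=MW\,[\Imag\Phi(0)+O(1/W)],\qquad\partial_ac=W\,[\Imag\Phi'(0)+O(1/W)].
$$
At $b=0$, differentiation of equation (\ref{quartic}) gives
$$
\Bigl(\frac{\alpha^2}{(1+\xi)^3}-\frac1{\xi^3}\Bigr)\,\xi'=\frac\alpha{(1+\xi)^2},
\qquad\text{whence}\qquad\Phi'(0)=\frac{\alpha\xi}{1+\xi}.
$$
Equation (\ref{quartic}) also gives $\Phi(0)=1/\xi+1+2\xi^2/x^2$. Hence
$$
\Imag\Phi'(0)=\frac{\alpha\Imag\xi}{|1+\xi|^2},\qquad
\Imag\Phi(0)=-\frac{\Imag\xi}{|\xi|^2}\Bigl(1-\frac{4|\xi|^2\Real\xi}{x^2}\Bigr).
$$
For small $x$ we have $\Imag\xi<0$, and the last bracket is $1+O(x)$. By part (2) of
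theorem \ref{exactTheorem},
$$
\beta W\gamma_W=-M\,\frac{\partial_ac}c=\Gamma+O(1/W).
$$
Finally, equation (\ref{quartic}) is a quartic with a real root in each of the
intervals $(-\infty,-1)$ and $(-1,0)$. So $\xi$ is its only root in the lower
half-plane.
\end{proof}

\appendix

\section{The Bessel integrals}\label{appendix}
Denote the eigenvalues of the integration variable in $\Theta$ by $\re^{\theta_i}$.
For $\Real\zeta>0$, Weyl's integration formula gives
\begin{equation}
\Theta(\zeta)=C\int_{\theta_1<\cdots<\theta_W}\;
\prod_{i<k}\Bigl(2\sinh\frac{\theta_k-\theta_i}2\Bigr)^\beta\,
\prod_i\re^{a\theta_i-2\zeta\cosh\theta_i}\,\rd\theta_i ,
\label{eigenvalues}
\end{equation}
where $C$ depends only on $W$ and $\beta$. The integrand is entire. We may replace the
real line by any Lipschitz path from $-\infty+\ri v$ to $\infty-\ri v$ with
$|v-\arg\zeta|<\pi/2$, the $\theta_i$ being ordered along the path. Indeed, during the
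deformation, the faces of the domain stay in the complex hyperplanes
$\theta_i=\theta_{i+1}$, on which a holomorphic $W$-form vanishes. So Stokes' theorem
applies. The choices $v=\pm\pi/2$ continue $\Theta$ to $|\arg\zeta|<\pi$.

Equation (\ref{macdonald}) is a matrix version of Macdonald's product formula
(Watson 1966, \S13.71).

\begin{lemma}
For every real $a$ and every $t\ne0$, equation (\ref{macdonald}) holds and all the
integrals $\Z_j(t)$ are finite.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'>0$. Since $\Theta$ is even in $a$,
$$
\Theta(\zeta)\Theta(\zeta')=\iint\Bigl(\frac{\det x}{\det y}\Bigr)^a
\re^{-\zeta\tr(x+x^{-1})-\zeta'\tr(y+y^{-1})}\,\rd^*x\,\rd^*y .
$$
Put
$$
A=\zeta x+\zeta'y,\qquad B=\zeta A^{-1/2}xA^{-1/2},\qquad
r=\frac{\zeta'}\zeta B(I-B)^{-1}.
$$
The Jacobian of the matrix beta integral gives $\rd^*x\,\rd^*y=\rd^*A\,\rd^*r$.
Moreover $\det x/\det y=\det r$, and
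$$
\tr(\zeta x^{-1}+\zeta'y^{-1})
=\tr A^{-1}\bigl(\zeta^2+\zeta'^2+\zeta\zeta'(r+r^{-1})\bigr).
$$
With $V=\zeta\zeta'A^{-1}$, we obtain
\begin{equation}
\Theta(\zeta)\Theta(\zeta')=\int_{\Omega_W}\K_a(V)\,
\re^{-\zeta\zeta'\tr V^{-1}-(\zeta/\zeta'+\zeta'/\zeta)\tr V}\,\rd^*V .
\label{productFormula}
\end{equation}

Since $x+x^{-1}\ge2I$, we have $\K_a(V)\le\re^{-2(1-\epsilon)\tr V}\K_a(\epsilon V)$
for $0<\epsilon<1$. By rescaling $V$, it follows that the integral converges whenever
$\zeta\zeta'>0$ and $\Real(\zeta/\zeta'+\zeta'/\zeta)>-2$. Set
$\zeta=|t|^{1/2}\re^{\ri\chi/2}$ and $\zeta'=|t|^{1/2}\re^{-\ri\chi/2}$. Analytic
continuation of equation (\ref{productFormula}) from imaginary $\chi$ yields equation
(\ref{macdonald}) for $-\pi<\chi<\pi$. The case $\chi=\pm\pi$ follows by monotone
convergence and the continuity of $\Theta$.

For $j<W$, the function $(\det V)^{-\beta(W-j)/2}\re^{-|t|\tr V^{-1}/2}$ is bounded on
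$\Omega_j$. So $\Z_j(t)$ is at most a constant times the integral $\Z_j(t/2)$ for the
strip of width $j$, which we have just shown to be finite.
\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Beenakker, C. W. J. 1997 Random-matrix theory of quantum transport.
{\em Rev. Mod. Phys.} {\bf 69}.

Bekerman, F., Figalli, A. \& Guionnet, A. 2015 Transport maps for $\beta$-matrix
models and universality. {\em Commun. Math. Phys.} {\bf 338}.

Bernadac, E. 1995 Random continued fractions and inverse Gaussian distribution on a
symmetric cone. {\em J. Theoret. Probab.} {\bf 8}.

Dorokhov, O. N. 1983 Electron localization in a multichannel conductor.
{\em Sov. Phys. JETP} {\bf 58}.

Drogin, R. 2025 Localization of one-dimensional random band matrices. Preprint.

Dyson, F. J. 1953 The dynamics of a disordered linear chain. {\em Phys. Rev.} {\bf 92}.

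Efetov, K. B. \& Larkin, A. I. 1983 Kinetics of a quantum particle in a long metallic
wire. {\em Sov. Phys. JETP} {\bf 58}.

Fan, J. \& Zou, G. 2026 Poisson statistics of one-dimensional random band matrices.
arXiv:2609.23389.

Faraut, J. \& Kor\'anyi, A. 1994 {\em Analysis on symmetric cones}. Oxford University
Press.

Forrester, P. J. 2013 Lyapunov exponents for products of complex Gaussian random
matrices. {\em J. Stat. Phys.} {\bf 151}.

Fyodorov, Y. V. \& Mirlin, A. D. 1991 Scaling properties of localization in random
band matrices: a $\sigma$-model approach. {\em Phys. Rev. Lett.} {\bf 67}.

G\"otze, F. \& Tikhomirov, A. 2005 The rate of convergence for spectra of GUE and LUE
matrix ensembles. {\em Cent. Eur. J. Math.} {\bf 3}.

Grabsch, A. 2026 Exact Lyapunov spectrum and localization length of the multichannel
disordered Schr\"odinger equation. arXiv:2611.34455.

Guionnet, A., Kozlowski, K. \& Little, A. 2024 Asymptotic expansion of the partition
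function for $\beta$-ensembles with complex potentials. Preprint.

Herz, C. S. 1955 Bessel functions of matrix argument. {\em Ann. Math.} {\bf 61}.

Letac, G. \& Seshadri, V. 1983 A characterization of the generalized inverse Gaussian
distribution by continued fractions. {\em Z. Wahrsch. Verw. Gebiete} {\bf 62}.

Marklof, J., Tourigny, Y. \& Wo{\l}owski, L. 2007 Pad\'e approximants of random
Stieltjes series. {\em Proc. R. Soc. A} {\bf 463}.

Marklof, J., Tourigny, Y. \& Wo{\l}owski, L. 2008 Explicit invariant measures for
products of random matrices. {\em Trans. Amer. Math. Soc.} {\bf 360}.

Newman, C. M. 1986 The distribution of Lyapunov exponents: exact results for random
matrices. {\em Commun. Math. Phys.} {\bf 103}.

R\"omer, R. A. \& Schulz-Baldes, H. 2010 The random phase property and the Lyapunov
spectrum for disordered multi-channel systems. {\em J. Stat. Phys.} {\bf 140}.

Schenker, J. 2009 Eigenvector localization for random band matrices with power law
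band width. {\em Commun. Math. Phys.} {\bf 290}.

Schulz-Baldes, H. 2004 Perturbation theory for Lyapunov exponents of an Anderson model
on a strip. {\em Geom. Funct. Anal.} {\bf 14}.

Shcherbina, M. 2014 Change of variables as a method to study general $\beta$-models:
bulk universality. {\em J. Math. Phys.} {\bf 55}.

Timushev, D. A., Tikhomirov, A. N. \& Kholopov, A. A. 2008 Rate of convergence to the
semicircular law for the Gaussian orthogonal ensemble. {\em Theory Probab. Appl.}
{\bf 52}.

Watson, G. N. 1966 {\em A treatise on the theory of Bessel functions}. Cambridge
University Press.

Wegner, F. 1979 Disordered system with $n$ orbitals per site: $n=\infty$ limit.
{\em Phys. Rev. B} {\bf 19}.

\endgroup

\end{document}
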